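\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath,times,fullpage}

\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\eps{\varepsilon}
\def\Tr{\operatorname{Tr}}
\def\diag{\operatorname{diag}}
\def\vol{\operatorname{vol}}
\def\cL{\mathcal L}
\def\cK{\mathcal K}
\def\cJ{\mathcal J}
\def\one{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Efficient Vector Balancing in Convex Sets of Small Gaussian Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Guo, Fang and Lu~\cite{GFL} proved the Koml\'os conjecture through a theorem on general convex sets. If a symmetric convex body $K$ supports a density that changes little under shifts, then any $n$ vectors of length at most one have a signed sum in $O(1)K$. This applies to every isotropic symmetric body, although the Gaussian measure of such a body can be exponentially small. The proof gives no efficient algorithm. Algorithms have since been found for the cube, but for a general isotropic body the best efficient guarantee has remained $O(\sqrt{\log n})K$.

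We give a randomized polynomial time algorithm that finds a signed sum in $O((\log\log n)^5)K$, for every body covered by the theorem of Guo, Fang and Lu. It needs only a membership oracle for $K$. For orthonormal vectors the factor improves to $O((\log\log n)^{3/2})$.
\end{abstract}

\section{Introduction}

Many rounding problems in combinatorics and optimization are instances of vector balancing; see the monograph of Bansal and Nikolov~\cite{BN}. The input consists of vectors $v_1,\ldots,v_n\in\RR^d$ and a symmetric convex body $K$ with norm $\|\cdot\|_K$. We seek a coloring $x\in\{-1,1\}^n$ with small discrepancy
$$\Big\|\sum_{j=1}^n x_jv_j\Big\|_K .$$

The classical results for general bodies are stated in terms of the Gaussian measure of $K$. If it is at least $e^{-\eps n}$ and the $v_j$ form the standard basis, the geometric form of Spencer's theorem~\cite{Spencer}, due to Gluskin~\cite{Gluskin} and Giannopoulos~\cite{Giannopoulos}, gives a \emph{partial} coloring. Rothvoss~\cite{Rothvoss} and Eldan and Singh~\cite{ES} showed how to find one. If the measure is at least $1/2$, Banaszczyk's theorem~\cite{Banaszczyk} gives a \emph{full} coloring of any unit vectors. Eldan and Singh made this algorithmic for the standard basis, and the Gram--Schmidt walk~\cite{BDGL,DGLN} does so in general.

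Guo, Fang and Lu~\cite{GFL} (see also \cite{KL}) obtained full colorings far below measure $1/2$. Call $K$ \emph{stable} if it supports a probability density $\rho$ such that
$$\|\rho(\cdot+h)-\rho\|_{L^1}\le |h|\qquad\text{for all }h\in\RR^d,$$
where $|h|$ is the Euclidean norm. They proved that vectors of length at most one have discrepancy $O(1)$ in every stable symmetric body. A cube of constant side is stable, and the Koml\'os conjecture follows. Brazitikos~\cite{Brazitikos} showed that a constant dilate of every isotropic body is stable.

The proof in \cite{GFL} applies $n$ nested transformations to $K$ and does not give an efficient algorithm. Polynomial time algorithms are now known for the Koml\'os problem~\cite{GFLalg,Li,AC}, but they work with the facets of the cube. For a body given by an oracle, the best guarantee we know of is that of the Gram--Schmidt walk, namely $O(\EE\|G\|_K)$ for a standard Gaussian vector $G$. For isotropic bodies this is of order $\sqrt{\log d}$ in the worst case; see the discussion in \cite{Brazitikos}.

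\subsection{Our Results}

We make the theorem of Guo, Fang and Lu algorithmic for all symmetric bodies, up to a power of $\log\log n$. Throughout, $n\ge3$.

\begin{theorem}\label{thm:main}
There is a randomized polynomial time algorithm that, given a membership oracle for a stable symmetric convex body $K\subset\RR^d$ and vectors $v_1,\ldots,v_n$ with $|v_j|\le1$, returns with probability at least $1-1/n$ a coloring $x\in\{-1,1\}^n$ with
$$\Big\|\sum_j x_jv_j\Big\|_K=O\big((\log\log n)^5\big).$$
\end{theorem}

The algorithm is not given the density $\rho$. We do not reach the constant bound of the existence theorem, and whether that is possible in polynomial time remains open.

The exponent is smaller in the setting of \cite{Rothvoss,ES}, where the vectors form the standard basis.

\begin{theorem}\label{thm:frame}
If in addition $\sum_jv_jv_j^T\preceq I$, then for any $x^0\in[-1,1]^n$ one can find in polynomial time, with probability at least $1-1/n$, a coloring $x$ with $\|\sum_j(x_j-x_j^0)v_j\|_K=O((\log\log n)^{3/2})$.
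\end{theorem}

By \cite[Theorem 5.3]{Brazitikos}, for every isotropic log-concave vector $X$ the body $K$ supports a density whose Fisher information matrix is at most $(C\,\EE\|X\|_K)^2I$. By Cauchy--Schwarz, $(C\,\EE\|X\|_K)K$ is then stable. Running our algorithm on the dyadic dilates of $K$ and keeping the best output gives the following.

\begin{corollary}
Let $K$ be any symmetric convex body, given by a membership oracle and by inner and outer radii. Given vectors of length at most one, one can find in randomized polynomial time a coloring of discrepancy $O((\log\log n)^5)\cdot\inf_X\EE\|X\|_K$, where $X$ ranges over all isotropic log-concave vectors.
\end{corollary}

The proof has three steps. In Section~\ref{sec:map} we build a map from the discrete cube into $O(\log\log n)K$ which is linear up to a small remainder. In Section~\ref{sec:walk} we give a random walk that rounds to a vertex while keeping an average of this nonlinear remainder small. These two steps suffice for Theorem~\ref{thm:frame}. In Section~\ref{sec:order} we arrange arbitrary vectors in batches, so that early batches have little effect on much later ones. Section~\ref{sec:proof} proves both theorems.

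\paragraph{Conventions.} Let $N=\max(2n,N_0)$ for a large absolute constant $N_0$, and put $L=\log N$ and $\ell=\log L$. The letter $C$ denotes absolute constants, and $G$ a standard Gaussian vector of the appropriate dimension. We count real arithmetic operations. A function is \emph{evaluable} if it is bounded by $N^{O(1)}$ and can be estimated within $\zeta$, at points of polynomial norm, in time $\mathrm{poly}(N,1/\zeta)$ with failure probability $e^{-N}$. This property is preserved by products, by averaging over a distribution that we can sample and, when the second derivatives are polynomially bounded, by differentiation. We nest these operations only to constant depth.

\section{A nearly linear map into the body}\label{sec:map}

We begin by reducing to a bounded body in the span of the vectors. Let $B_2$ be the Euclidean unit ball.

\begin{lemma}
A stable symmetric body $K$ contains $B_2$. If $E$ is a subspace of dimension $k\ge1$, then $C(K\cap E\cap kB_2)$ is stable in $E$.
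\end{lemma}
\begin{proof}
Every one-dimensional marginal of $\rho$ has total variation at most $1$, so it is bounded by $1/2$. Thus $K$ has width at least $2$ in every direction.

Let $Y\sim\rho$, and let $Z$ be independent and uniform on $E\cap kB_2$. A shift by $h\in E$ changes the density of $Z$ by at most $C|h|$ in $L^1$. Hence it changes the conditional density of $Y$, given $Y+Z$, by at most $C|h|$ on average. Let $Y'$ be a conditionally independent copy of $Y$. Then $Y-Y'$ lies in $2(K\cap E\cap kB_2)$, and the shift changes its density by at most $C|h|$.
\end{proof}

We may therefore assume that $d\le n$ and $B_2\subset K\subset CdB_2$. The next lemma extracts from the oracle all that we need to know about $K$. Its proof goes through Fisher information, which was brought to discrepancy theory by Smirnov and Vershynin~\cite{SV}.

\begin{lemma}\label{lem:lip}
One can construct in polynomial time a smooth $2$-Lipschitz map $F:\RR^d\to CK$, evaluable together with its second derivatives, such that $\|\nabla\partial_uF\|_{HS}^2\le2|u|^2$ for all $u$, and $\EE\nabla F(G)=I$ up to an error $N^{-10}$.
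\end{lemma}

Since $B_2\subset K$, this last error has no effect on our bounds and we omit it below.

\begin{proof}
Put $\tau=1/48$, $\kappa=\tau/128$ and $K_0=(2/\kappa)K$. Dilate $\rho$ by $1/\kappa$ and convolve it with the uniform measure on $K_0/2$. This gives a density $\rho_0\le2^d/\vol K_0$ on $K_0$ with $\|\rho_0(\cdot+h)-\rho_0\|_1\le\kappa|h|$.

Fix a positive definite matrix $Q$ of trace one and let $h\sim\mathcal N(0,\tau Q)$. The operator $Pf=\one_{K_0}\EE f(\cdot+h)$ on $L^2(K_0)$ is positive semidefinite. For a unit vector $f$,
$$\langle f,Pf\rangle=1-\tfrac12\EE\|f(\cdot+h)-f\|_2^2 .$$
For $f=\sqrt{\rho_0}$ this is at least $1-\kappa/2$. Since $P$ preserves positivity,
$$\langle\one,P^{2k}\one\rangle/\vol K_0\ge2^{-d}\langle f,P^{2k}f\rangle\ge2^{-d}(1-\kappa/2)^{2k}.$$
Take $k=\lceil d/\kappa\rceil$ and $\psi=P^k\one/\|P^k\one\|_2$. The sequence $\langle\one,P^i\one\rangle$ is log-convex, so $\langle\psi,P\psi\rangle\ge2^{-d/2k}(1-\kappa/2)\ge1-\kappa$. That is,
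\begin{equation}\label{eq:psi}
\EE\|\psi(\cdot+h)-\psi\|_2^2\le2\kappa .
\end{equation}
The density $\psi^2$ is the middle marginal of the measure on $K_0^{2k+1}$ with density proportional to
$$\exp\Big(-\frac1{2\tau}\sum_i|Q^{-1/2}(y_{i+1}-y_i)|^2\Big).$$
In particular it is log-concave.

Let $Y\sim\psi^2$, let $p$ be the density of $Y+G$, and put $m(y)=\EE[Y\mid Y+G=y]$. The matrix $\nabla m=I+\nabla^2\log p$ is the conditional covariance of $Y$. It lies between $0$ and $I$ by the Brascamp--Lieb inequality~\cite{BL}. Thus $F_Q(z)=\EE\,m(Y+z)$ is a $1$-Lipschitz map into $K_0$, and $\EE\nabla F_Q(G)=I-\mathcal I_Q$, where $\mathcal I_Q$ is the Fisher information matrix of $p$.

We claim that $\Tr(Q\mathcal I_Q)\le1/4$. For fixed $h$, the function $s=\partial_h\log p$ satisfies $-|h|^2\le\partial_hs\le0$. Integration by parts gives $\int s^2p\le|h|^2$ and $\int s^4p\le3|h|^4$. Therefore
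$$\|\partial_h^2\sqrt p\|_2=\|(s^2/4+\partial_hs/2)\sqrt p\|_2\le|h|^2 .$$
Convolution does not increase Hellinger distance, so Taylor's formula gives $\|\partial_h\sqrt p\|_2\le\|\psi(\cdot+h)-\psi\|_2+|h|^2/2$. By \eqref{eq:psi},
$$\tau\Tr(Q\mathcal I_Q)=4\EE\|\partial_h\sqrt p\|_2^2\le16\kappa+6\tau^2=\tau/4 .$$

Now use matrix multiplicative weights~\cite{AK}, taking $Q_t$ proportional to $\exp(0.1\sum_{i<t}\mathcal I_{Q_i})$. The Golden--Thompson inequality gives
$$\Tr\exp\Big(0.1\sum_{i\le t}\mathcal I_{Q_i}\Big)\le d\exp\big((e^{0.1}-1)t/4\big).$$
So after $O(L)$ rounds the average $F_0$ of the maps $F_{Q_t}$ has $H=\EE\nabla F_0(G)\succeq0.6I$. This leaves room for using estimates of the $\mathcal I_{Q_t}$. Put $A=H^{-1}/4$, so that $\|A\|<1/2$, and define
$$F(z)=4\,\EE F_0\big(Az+(I-A^2)^{1/2}G\big).$$
This map is $2$-Lipschitz and $\EE\nabla F(G)=I$. Gaussian integration by parts and Bessel's inequality give $\|\nabla\partial_uF\|_{HS}^2\le\|(I-A^2)^{-1/2}A\|^2\cdot4|u|^2\le2|u|^2$.

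Finally, $Q_t\succeq N^{-O(1)}I$. Hence the measure on $K_0^{2k+1}$, and its conditional version given $Y+G=y$, can be sampled in polynomial time~\cite{LV}. This makes $F_{Q_t}$, $\mathcal I_{Q_t}$ and $F$ evaluable. As $F$ is a Gaussian average of a bounded map, its derivatives of any fixed order are evaluable too.
\end{proof}

Next we remove most of the nonlinear part. The device is the one behind Pisier's $K$-convexity inequality~\cite{Pisier}; see also \cite{BM}. We identify a function on $\{-1,1\}^m$ with its multilinear extension $\sum_\alpha\hat f(\alpha)\prod_{j\in\alpha}z_j$.

\begin{lemma}\label{lem:pisier}
Let $\cK$ be a symmetric convex body, let $\Psi:\RR^m\to\cK$ be smooth and evaluable, and put $p_j=\EE\partial_j\Psi(G)$. For $1/N\le\eps\le1/2$ there is a multilinear map $r$, evaluable on $[-7,7]^m$, such that $r(0)=0$,
$$\sum_jz_jp_j+r(z)\in C\log(1/\eps)\,\cK\qquad\text{for all }z\in[-7,7]^m,$$
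and, for all $j\ne l$,
$$\sum_{\alpha\ni j}49^{|\alpha|}|\hat r(\alpha)|^2\le C\eps^2\EE|\partial_j\Psi(G)|^2,\qquad
\sum_{\alpha\ni j,l}49^{|\alpha|}|\hat r(\alpha)|^2\le C\eps^2\EE|\partial_j\partial_l\Psi(G)|^2 .$$
\end{lemma}
\begin{proof}
M.~Riesz's interpolation formula~\cite[Chapter X]{Zygmund} writes $g'(0)$, for trigonometric polynomials $g$ of degree at most $q$, as a combination of $2q$ values of $g$. The absolute values of its coefficients sum to $q$. Apply it to the powers of $\frac12\sin\theta$. We get nodes $|t_i|\le1/2$ and weights with $\sum|c_i|=2q$, such that $\mu_k=\sum_ic_it_i^k$ equals $\one_{k=1}$ for $k\le q$. For $k>q$ we have $|\mu_k|\le2q2^{-q}$, which is at most $\eps$ for some $q=O(\log(1/\eps))$.

The map $\Psi^\sharp(z)=\sum_ic_i\EE\Psi(t_iz+\sqrt{1-t_i^2}\,G)$ takes values in $2q\cK$. Its Hermite components of degree $k$ are those of $\Psi$ multiplied by $\mu_k$. For $\sigma\in\{-1,1\}^m$ put $f(\sigma)=\EE\Psi^\sharp(\sigma_1|G_1|,\ldots,\sigma_m|G_m|)$, and define
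$$r(z)=7\sqrt{\pi/2}\,f(z/7)-\sum_jz_jp_j .$$
We have $\hat f(\alpha)=\EE[\Psi^\sharp(G)\prod_{j\in\alpha}\operatorname{sign}G_j]$, so the linear part of $\Psi^\sharp$ cancels in $r$. The product of signs is a unit vector in the span of the Hermite polynomials whose set of variables is exactly $\alpha$. Hence $49^{|\alpha|}|\hat r(\alpha)|^2$ is at most $C\eps^2$ times the squared norm of the component of $\Psi$ in this span. Summing over $\alpha$ gives both bounds.
\end{proof}

If we take $\Psi=F$ and $\eps=1/N$ in this proof, then $\EE|\Psi^\sharp(G)-G|^2\le4d\eps^2\le1$. Consequently
\begin{equation}\label{eq:gauss}
\EE\|G\|_K\le CL .
\end{equation}

\section{A random walk for nonlinear discrepancy}\label{sec:walk}

Write $D_jf$ for the derivative of a multilinear function $f$ in its $j$-th variable. We say that $Z$ is \emph{dominated} by $Z'$ if $\EE g(Z)\le\EE g(Z')$ for all convex $g$. Put $a=10^{-4}$, and define $\eta=\Theta(\ell^{-1/2})$ by
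\begin{equation}\label{eq:eta}
\exp\Big(a\Big(\frac1{50\eta^2}-16\Big)\Big)=L^2 .
\end{equation}
This section is devoted to the following lemma.

\begin{lemma}\label{lem:main}
Let $m\le N$, let $\phi$ map $\{-1,1\}^m$ into a Hilbert space, and let $f$ map it into $\RR^{m'}$ with $m'\le4N$. Suppose that $f$ and the kernel $\langle\phi(\sigma),\phi(\sigma')\rangle$ are evaluable, and that for every $j$,
$$|D_jf|\le|D_j\phi|\ \text{ on }\{-1,1\}^m,\qquad\sum_{\alpha\ni j}20^{|\alpha|}|\hat\phi(\alpha)|^2\le1 .$$
Given $x^0\in[-1,1]^m$, one can find in polynomial time a coloring $x$ and probability measures $\nu_1,\nu_2$ on $\{-1,1\}^m$ such that, with probability at least $1-N^{-3}$:
\begin{enumerate}
\item[(i)] $x-x^0=(\EE_{\nu_1}\sigma+\EE_{\nu_2}\sigma)/\eta$, up to $N^{-5}$ in each coordinate;
\item[(ii)] for $i=1,2$, the vector $\EE_{\nu_i}f-\hat f(\emptyset)$ is within $N^{-5}$ of a random vector dominated by $L^{11}G$.
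\end{enumerate}
Both measures can be sampled in polynomial time without access to $f$ or $\phi$.
\end{lemma}

The two measures come from two phases of a walk. The first phase colors all coordinates outside a set on which the variables hardly interact. The second phase colors that set.

\subsection{The walk}

The steps are chosen with the following result of Bansal and Garg~\cite{BG}, in the form stated in \cite[Section 2.3]{Bansal}.

\begin{theorem}[Bansal--Garg]\label{thm:BG}
Let $b>0$ and $\chi>1$. Given at most $(1-b-1/\chi)s$ homogeneous linear constraints on $\RR^s$, there is a matrix $U\succeq0$ whose range satisfies them, with $U_{jj}\le1$, $\Tr U\ge bs$ and $U\preceq\chi\diag U$. It can be found by semidefinite programming.
\end{theorem}

We also use the Bonami inequality $\|g\|_q^2\le\sum_\alpha(q-1)^{|\alpha|}|\hat g(\alpha)|^2$ for $q\ge2$; see \cite[Chapter 9]{OD}. By Minkowski's inequality it holds for functions with values in a Hilbert space.

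The state of the walk is a vector $u$ and a matrix $\Gamma$, both initially zero. There is a shrinking set $A$ of \emph{alive} coordinates, and we write $s=|A|$. In one step we choose $U$ on $\RR^A$ by Theorem~\ref{thm:BG}, draw a standard Gaussian $\xi$, and set
$$u\leftarrow u+\gamma U^{1/2}\xi,\qquad\Gamma\leftarrow\Gamma+\gamma^2U .$$
We say that a step takes time $\gamma^2$. A function $g$ of the state has \emph{drift} $\cL g=\langle U,\partial_\Gamma g+\frac12\nabla^2g\rangle$ and \emph{volatility} $\nabla g\,U\,\nabla g^T$. Here $\nabla$ and $\partial_j$ refer to $u$. In the analysis we stop the walk as soon as one of a list of invariants fails.

\begin{lemma}\label{lem:ito}
Suppose that the walk lasts for time at most $T$, where $1\le T\le N$. Suppose that $g$ and its first three derivatives are bounded by $P=N^{O(1)}$ within distance $1/P$ of all reachable states that satisfy the invariants. Let $\gamma$ be a small enough inverse polynomial and let $v\ge1$. Each of the following holds, up to and including the last step, with probability $1-O(N^{-6})$.
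\begin{enumerate}
\item[(a)] If $g\ge0$, $\cL g\le0$, and initially $g\le g_0$ where $g_0\ge1/P$, then $g\le N^6g_0$ throughout.
\item[(b)] If $\cL g\le0$ and the volatility is at most $v$, then $g$ never exceeds its initial value by more than $L\sqrt{vT}$.
\item[(c)] If $g$ is vector valued, $\cL g=0$ and the volatility is at most $vI$, then the total change of $g$ is within $N^{-6}$ of a vector dominated by $2\sqrt{vT}\,G$.
\end{enumerate}
The hypotheses on drift and volatility may be violated by $P\gamma$. In (a), $g$ may be replaced by a smaller such function between steps.
\end{lemma}
\begin{proof}
Stop also after any step with $|\xi|>N$, an event of negligible probability. In any other step, Taylor's formula shows that $g$ changes by $\gamma\nabla g\,U^{1/2}\xi+\gamma^2\cL g$, plus $\gamma^2$ times a centered quadratic form in $\xi$, plus at most $N^{O(1)}\gamma^3$. There are at most $T/\gamma^2$ steps. By Doob's inequality, with probability $1-N^{-6}$ all partial sums of the last two terms and of the permitted drift errors are below $\sqrt\gamma$.

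The first terms form a martingale $Z$ with conditionally Gaussian increments. The Gaussian maximal inequality gives (b). If (a) fails, then $Z$ reaches $N^6g_0/2$ before falling below $-2g_0$, which has probability $O(N^{-6})$ by optional stopping. In (c), the conditional covariances sum to at most $4vTI$. Adding one more Gaussian increment with the missing covariance produces a vector distributed as $2\sqrt{vT}\,G$. Jensen's inequality finishes the proof.
\end{proof}

In both phases we will have $U\preceq10\diag U$ and $|u_j|\le4\eta$. We measure how long a coordinate has been moving by
$$Y_j=\exp\big(a(\Gamma_{jj}/2-u_j^2)/\eta^2\big)\ \ge\ 0.99 .$$
Every monomial $y=\prod_jY_j^{b_j}$ with $0\le b_j\le10$ has nonpositive drift, because
\begin{equation}\label{eq:monomial}
\frac{\cL y}{y}\le\sum_jU_{jj}\Big(-\frac{ab_j}{2\eta^2}+\frac{20a^2b_j^2u_j^2}{\eta^4}\Big)\le\sum_j\frac{ab_jU_{jj}}{\eta^2}\Big(-\frac12+3200a\Big)\le0 .
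\end{equation}

\subsection{The first phase}

The state defines a measure $\nu_1$ as follows. Draw $z=u+(I-\Gamma)^{1/2}G$, and then draw independent signs $\sigma_j$ with means $\sin z_j$. Initially $\nu_1$ is uniform. Write $\langle g\rangle=\EE_{\nu_1}g$ for a function $g$ on the discrete cube. The heat equation and the chain rule give
\begin{equation}\label{eq:harmonic}
\cL\langle g\rangle=0,\qquad|\partial_j\langle g\rangle|\le\langle|D_jg|\rangle .
\end{equation}
The current fractional coloring is
$$x_j=x_j^0+\langle\sigma_j\rangle/\eta=x_j^0+e^{-(1-\Gamma_{jj})/2}\sin(u_j)/\eta .$$
A coordinate leaves $A$ as \emph{colored} once $|x_j|\ge1-N^{-6}$. Otherwise it leaves as \emph{deferred} once $\Gamma_{jj}\ge1/25$. The steps are small, so $|x_j-x_j^0|\le2$ and hence $|u_j|\le4\eta$. By \eqref{eq:eta}, $Y_j\le2L^2$ always holds, and $Y_j\ge L^2$ if $j$ is deferred.

We will impose fewer than $4s/5$ constraints, so we can take $b=1/10$ and $\chi=10$ in Theorem~\ref{thm:BG}. Then $\Gamma\preceq10\diag\Gamma\preceq I/2$. Since $\Tr U\ge s/10$, the number $s$ halves within each unit of time. The phase thus lasts for time at most $2L$.

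\paragraph{The quantities to be controlled.}
Let $X=C_1L$, where the constant $C_1$ is so large that $N^82^{-X}\max|\phi|^2\le1$. For $k\ge1$ define $\theta_k\in(0,1]$ by $L^{2\theta_k}=1+X/k$. Note that $k\theta_k\le X/2\ell\le L$. For nonempty $\alpha$, write $\theta_\alpha=\theta_{|\alpha|}$ and
$$w_\alpha=19^{|\alpha|}|\hat\phi(\alpha)|^2,\qquad y_\alpha=\prod_{i\in\alpha}Y_i^{\theta_\alpha}\le e^{2X}=N^{O(1)} .$$
Define
$$R_j=\sum_{\alpha\ni j}w_\alpha y_\alpha,\qquad
R_{jk}=\sum_{\alpha\ni j,k}\theta_\alpha w_\alpha y_\alpha,\qquad
Q_j=\langle|D_j\phi|^2\rangle+\sum_{\alpha\ni j}w_\alpha y_\alpha Y_j^{-\theta_\alpha}.$$
A bound on $R_j$ will show that the deferred variables hardly interact. A bound on $Q_j$ controls the $j$-th column of $\nabla\langle f\rangle$. Both quantities have nonpositive drift, by \eqref{eq:monomial} and \eqref{eq:harmonic}.

For $j\ne k$ let $g_{jk}=\big|D_k(|D_j\phi|^2)\big|+\big|D_j(|D_k\phi|^2)\big|$, where the squares are taken on the discrete cube. Then
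$$|\partial_kQ_j|\le\langle g_{jk}\rangle+R_{jk}/\eta\quad(k\ne j),\qquad\partial_jQ_j=0,\qquad|\partial_kR_j|\le R_{jk}/\eta\quad(\text{all }k).$$
Let $M$ be the symmetric matrix indexed by $A$, with zero diagonal and with
$$M_{jk}=L^{-1}\big(\langle g_{jk}^{10}\rangle+(R_{jk}/\eta)^{10}+m^{-5}\big)^{1/5}\qquad(j\ne k).$$
The bounds above, together with \eqref{eq:monomial} and \eqref{eq:harmonic}, give
\begin{equation}\label{eq:M}
(\partial_kQ_j)^2\le4LM_{jk},\qquad\cL(M_{jk}^5)\le0 .
\end{equation}
Put $\Phi=\one^T(I-M)^{-1}\one$. The invariants of this phase are
\begin{equation}\label{eq:inv}
\lambda_{\max}(M)<1,\qquad\Phi\le2N^7,\qquad Q_j\le L^3\ \ (j\in A),\qquad R_j\le L^{11}\ \ (j\in[m]).
\end{equation}

They hold at the start. Indeed, $Q_j\le2$ and $R_j\le1$. The numbers $w_{jk}=\sum_{\alpha\ni j,k}w_\alpha\le1$ satisfy $\sum_kw_{jk}\le\max_ii(19/20)^i\le8$. Also, $D_k(|D_j\phi|^2)$ is twice the inner product of $D_kD_j\phi$ with the average of $D_j\phi$ over $\sigma_k$. So H\"older's inequality and the Bonami inequality with $q=20$ give $\|g_{jk}\|_{10}^2\le16w_{jk}$. The row sums of $M$ are therefore at most $(129+8\eta^{-2})/L\le1/2$, and $\Phi\le2m$.

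\paragraph{The constraints.}
Let $\pi=(I-M)^{-1}\one$. We require the following of every $h$ in the range of $U$.
\begin{enumerate}
\item $(\partial_hM)\pi$ is orthogonal to all eigenvectors of $M$ with eigenvalue above $1/2$.
\item $\partial_hQ_j=0$ for every $j\in A$ with $\sum_kM_{jk}>20$.
\item $h$ is orthogonal to the right singular vectors of $\nabla\langle f\rangle$, restricted to $\RR^A$, whose squared singular value exceeds $20L^3$.
\end{enumerate}
The matrix $M$ is nonnegative, so its eigenvalues lie in $(-1,1)$. \emph{Its trace is zero}, so there are fewer than $2s/3$ constraints of the first kind. There are fewer than $s/20$ of the second kind, as $\one^TM\one<s$. There are fewer than $s/20$ of the third, as $|\partial_j\langle f\rangle|^2\le Q_j\le L^3$. The total is below $4s/5$.

Bounding the number of constraints by a top eigenvalue, and protecting that eigenvalue by constraints of the first kind, are ideas from the algorithm for the cube in \cite{GFLalg}. That algorithm counts eigenvalues after removing the large entries of each row, a step we cannot take for a general body. We use the zero diagonal instead.

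\begin{lemma}\label{lem:phase1}
With probability $1-O(N^{-5})$, the invariants \eqref{eq:inv} hold until $A$ is empty, and $\nu_1$ satisfies part (ii) of Lemma~\ref{lem:main}.
\end{lemma}
\begin{proof}
Let $h\sim\mathcal N(0,U)$ and $\dot M=\partial_hM$. By \eqref{eq:M}, $\cL M_{jk}\le-2\EE\dot M_{jk}^2/M_{jk}$. Using the first constraint,
$$\cL\Phi=\pi^T(\cL M)\pi+\EE(\dot M\pi)^T(I-M)^{-1}\dot M\pi
\le-2\EE\sum_{j\ne k}\pi_j\pi_k\frac{\dot M_{jk}^2}{M_{jk}}+2\EE|\dot M\pi|^2 .$$
We have $\pi\ge0$ and $M\pi\le\pi$ coordinatewise. So Cauchy--Schwarz gives
$$(\dot M\pi)_j^2\le(M\pi)_j\sum_{k\ne j}\pi_k\frac{\dot M_{jk}^2}{M_{jk}}\le\pi_j\sum_{k\ne j}\pi_k\frac{\dot M_{jk}^2}{M_{jk}},$$
and $\cL\Phi\le0$. Removing a coordinate from $A$ decreases $\Phi=\sum_i\one^TM^i\one$. By Lemma~\ref{lem:ito}(a), $\Phi$ stays below $2N^7$. The top eigenvector of $M$ can be taken nonnegative, so $\Phi\ge1/(1-\lambda_{\max}(M))$. Hence no step can carry $\lambda_{\max}(M)$ to $1$.

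While $j$ is alive, the second constraint and \eqref{eq:M} bound the volatility of $Q_j$ by $800L$. Lemma~\ref{lem:ito}(b) gives $Q_j\le2+40L^2$.

For $k\in A$ we have $R_{jk}\le R_k\le2L^2Q_k\le2L^5$. Also $\sum_kR_{jk}\le LR_j$. So for every $j$, alive or not, the volatility of $R_j$ is at most
$$10\eta^{-2}\sum_{k\in A}R_{jk}^2\le20\eta^{-2}L^6R_j\le L^{18}.$$
Lemma~\ref{lem:ito}(b) gives $R_j\le1+2L^{10.5}$.

Finally, the third constraint bounds the volatility of $\langle f\rangle$ by $200L^3I$, and Lemma~\ref{lem:ito}(c) applies.
\end{proof}

\subsection{The second phase}

Let $S$ be the set of deferred coordinates. We first show that $D_j\phi$ is almost never large as a function of these variables. Let $\mathcal B$ be the set of $\sigma_S\in\{-1,1\}^S$ such that $\EE[\,|D_j\phi|^2\mid\sigma_S]>L^{11}$ for some $j\in S$, where the expectation is under the uniform measure.

\begin{lemma}\label{lem:sparse}
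The uniform measure of $\mathcal B$ is at most $m^22^{-X}$.
\end{lemma}
\begin{proof}
If $|\alpha|=k$, then at the end of the first phase $y_\alpha\ge0.99^k(1+X/k)^{|\alpha\cap S|}$. So $R_j\le L^{11}$ implies
$$\sum_{\alpha\ni j,\ |\alpha|=k}(1+X/k)^{|\alpha\cap S|}|\hat\phi(\alpha)|^2\le16^{-k}L^{11}.$$
Let $\phi_k$ be the part of $\phi$ of degree $k$. View $D_j\phi_k$ as a function of $\sigma_S$ with values in the $L^2$ space of the other variables. By the Bonami inequality with $q=2+X/k$, its $L^q$ norm is at most $4^{-k}L^{5.5}$. Thus its norm exceeds $2^{-k}L^{5.5}$ with probability at most $2^{-kq}\le2^{-X}$. A union bound over $j$ and $k$ and the triangle inequality finish the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $x'$ be the fractional coloring after the first phase. Start a new walk on $\RR^S$ with $A=S$ and $x=x'+u/\eta$. Now a coordinate leaves $A$ only when it is colored.

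To define $\nu_2$, draw a Gaussian vector $z\in\RR^S$ with mean $u$ and covariance
$$\Sigma=L^{-2}I+\diag\Gamma-\Gamma .$$
Then draw independent signs whose means are $z_j$ clipped to $[-1,1]$ for $j\in S$, and $0$ for $j\notin S$. Initially $\nu_2$ is uniform. We now write $\langle g\rangle=\EE_{\nu_2}g$. The invariants are
$$Y_j\le N^6\quad(j\in S),\qquad\langle\one_{\mathcal B}\rangle\le N^82^{-X}.$$
The first implies $\Gamma_{jj}\le L$. The second implies, by the choice of $X$, that $|\partial_j\langle f\rangle|^2\le\langle|D_j\phi|^2\rangle\le2L^{11}$.

Put $\beta=L^{-4}$. We only require orthogonality to the right singular vectors of $\nabla\langle f\rangle$ on $\RR^A$ with squared singular value above $2L^{11}/\beta$. These are fewer than $\beta s$ constraints, so we can take $b=\beta$ and $\chi=1+3\beta$. Then $\Gamma-\diag\Gamma\preceq3\beta LI$, and hence $\Sigma\succeq L^{-2}I/2$. The number $s$ halves within time $2L/\beta$, so the phase lasts for time at most $4L^6$.

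For any function $g$ on the discrete cube, the heat equation gives $\cL\langle g\rangle=\frac12\sum_jU_{jj}\partial_j^2\langle g\rangle$. If $z_j$ were not clipped, $\langle g\rangle$ would be affine in $u_j$. The variable $z_j$ has variance $L^{-2}$ and mean at most $1/2$ in absolute value, so clipping changes it by $e^{-\Omega(L^2)}$ in $L^2$ norm. Gaussian integration by parts therefore gives
$$|\cL\langle g\rangle|\le e^{-\Omega(L^2)}\max|g|,$$
which is within the error allowed in Lemma~\ref{lem:ito}.

Part (a) of that lemma, with \eqref{eq:monomial} and Lemma~\ref{lem:sparse}, shows that the invariants persist. The volatility of $\langle f\rangle$ is at most $4L^{15}I$, so part (c) gives (ii) for $\nu_2$. At the end, round each $x_j$ to the nearest sign. Since $\EE_{\nu_2}\sigma=u$ up to $e^{-\Omega(L^2)}$, we obtain (i). The running time is treated next.
\end{proof}

\subsection{The algorithm}

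All the functions above satisfy the smoothness assumption of Lemma~\ref{lem:ito}. Indeed, the Gaussian covariances, the entries $M_{jk}$ with $j\ne k$, and the gap $1-\lambda_{\max}(M)$ are at least inverse polynomial, and each $y_\alpha$ is at most polynomial.

To form its constraints, the algorithm needs the values and gradients of $Q_j$, $M_{jk}$ and $\langle f\rangle$. It estimates them, and solves the semidefinite program, to accuracy $\gamma$. Our counts of constraints have constant slack. Our bounds on drift and volatility depend on these data in a polynomially Lipschitz way. So they remain true up to $N^{O(1)}\gamma$, as Lemma~\ref{lem:ito} permits. In the analysis we also stop at a failed estimate.

The averages $\langle\cdot\rangle$ are evaluable by sampling. It remains to treat the sums involving $w_\alpha y_\alpha$. Their terms of degree $k$ contribute at most $(19/20)^kN^{O(1)}$, so for accuracy $\zeta$ only $k=O(\log(N/\zeta))$ matters. After scaling the $Y_i^{\theta_k}$ into $[0,1]$, it suffices to estimate the coefficients of
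$$g(\tau)=\sum_{\alpha\supset J}|\hat\phi(\alpha)|^2\prod_{i\in\alpha\setminus J}\tau t_i,\qquad t\in[0,1]^m,\quad J=\{j\}\text{ or }\{j,l\}.$$
For $|\tau|\le1$ we have $g(\tau)=\EE\langle D_J\phi(\sigma),D_J\phi(\sigma')\rangle$. Here $D_J=\prod_{j\in J}D_j$, and the $(\sigma_i,\sigma_i')$ are independent pairs of uniform signs with correlation $\tau t_i$. So $g$ is evaluable. It is within $20^{-q}$ of its truncation to degree $q$. Interpolation at the Chebyshev nodes recovers the coefficients of that truncation and multiplies errors by $O(3^q)$. Taking $q=O(\log(N/\zeta))$ gives a polynomial running time.

\section{Ordering the vectors}\label{sec:order}

When $\sum_jv_jv_j^T$ has large eigenvalues, we round the coordinates in batches. Later coordinates absorb part of the error of earlier ones, as in Babai's algorithm~\cite{Babai} and the Gram--Schmidt walk~\cite{BDGL}. There may be about $\log n$ batches, so we cannot add their errors by the triangle inequality. Many batches must share one map from Section~\ref{sec:map}, and for this they must interact weakly.

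With $F$ from Lemma~\ref{lem:lip}, we measure interaction by
$$c(y,v)=\EE|\partial_y\partial_vF(G)|^2 .$$
This is a positive semidefinite quadratic form in each argument, and its trace in $y$ is at most $2|v|^2$. Put $\Lambda=L^{28}$.

\begin{lemma}\label{lem:order}
Let $10^4\le\lambda\le L$. With probability $1-O(N^{-2})$ one can compute in polynomial time:
\begin{itemize}
\item an ordered partition of $[n]$ into batches;
\item positive integer levels $\omega(j)$, constant on batches and nondecreasing along the order, with $\Lambda^{\omega(j)}\le N^2$;
\item a grouping of the batches into $O(\ell)$ classes, each with at most one batch of each level;
\item numbers $o_{ij}$, which vanish unless $i$ lies in a later batch than $j$.
\end{itemize}
The vectors $\tilde v_j=v_j+\lambda^{-1/2}\sum_io_{ij}v_i$ satisfy the following for every class $\cJ\subset[n]$, every $j\in\cJ$ and every $i\in[n]$:
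\begin{gather}
\sum_{l\in\cJ}\tilde v_l\tilde v_l^T\preceq4\lambda I,\qquad\sum_ko_{kj}^2\le2,\qquad\sum_{l\in\cJ}o_{il}^2\le12,\label{eq:frame}\\
\sum_{l\in\cJ:\ \omega(l)>\omega(j)}\Lambda^{\omega(l)-\omega(j)}\Big(c(\tilde v_j,\tilde v_l)+\sum_ko_{kj}^2o_{kl}^2\Big)\le24 .\label{eq:decay}
\end{gather}
\end{lemma}

The proof uses the algorithmic form of the Kadison--Singer theorem of Marcus, Spielman and Srivastava~\cite{MSS}.

\begin{theorem}[Ezeunala--Jiang~\cite{EJ}]\label{thm:KS}
Given rational symmetric matrices $H_j$ of rank at most one, one can find in polynomial time signs $s_j$ with $\|\sum_js_jH_j\|\le13\|\sum_jH_j^2\|^{1/2}$.
\end{theorem}

We also need the formula for ridge regression. Let $e_j$ be orthonormal vectors that are orthogonal to vectors $u_j$, and let $A_S=\sum_{i\in S}u_i\otimes u_i$. Project the vectors $u_j+\sqrt\lambda e_j$ with $j\notin S$ orthogonally to those with index in $S$. The projections have Gram matrix
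\begin{equation}\label{eq:ridge}
\lambda\delta_{jk}+\lambda\langle u_j,(\lambda I+A_S)^{-1}u_k\rangle .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
We work in $\RR^d\oplus\RR^n$ with the vectors $a_j=v_j+\sqrt\lambda e_j$. Let $\Pi_S$ be the orthogonal projection onto $\{a_i:i\in S\}^\perp$. By estimating $c(\cdot,v_i)$ from above, compute forms $\bar c_i\ge c(\cdot,v_i)$ of trace at most $3$. Set $H_i(y,z)=\bar c_i(y)+z_i^2$.

\emph{Levels.} Let $W=1+\lceil L/\log\Lambda\rceil$ and $p=1/(4\Lambda^3)$. We grow nested sets $S_1\supset\cdots\supset S_W$ from empty sets, and put $S_w=\emptyset$ for $w>W$. Whenever an index is inserted in $S_w$ with $w<W$, it is also inserted in $S_{w+1}$ with probability $p$. In terms of the current sets, define
$$H^{(w)}=\sum_{k\ge2}\Lambda^k\sum_{i\in S_{w+k}}H_i .$$
First insert all indices in $S_1$. Then, as long as there are $w$ and $j\in S_w\setminus S_{w+1}$ with $H^{(w)}(\Pi_{S_{w+1}}a_j)>1$, insert $j$ in $S_{w+1}$. Call such an insertion \emph{forced}. The process ends after at most $nW$ insertions.

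Consider the nonnegative quantity $\Tr(H^{(w)}\Pi_{S_{w+1}})$, which starts at zero. An insertion in $S_{w+k}$ with $k\ge2$ raises it by at most $4\Lambda^k$. An insertion in $S_{w+1}$ never raises it, and a forced one lowers it by at least $1/(\lambda+1)$. So the expected final sizes $s_w=\EE|S_w|$ satisfy
$$s_{w+1}\le ps_w+8L\sum_{k\ge2}\Lambda^ks_{w+k}.$$
For $Z=\sum_ws_w\Lambda^{3(w-1)}$ this gives
$$Z\le n+Z/4+8LZ\sum_{k\ge2}\Lambda^{3-2k}\le n+Z/2 .$$
Thus $Z\le2n$, and $S_W$ is empty with probability at least $1-N^{-2}$.

Let $V_w=\sum_{j\in S_w}v_jv_j^T$. If $\xi$ is a Bernoulli variable of mean $p$ and $|v|\le1$, then $\log\EE e^{-\xi vv^T}\preceq-\frac p2vv^T$. For adapted symmetric matrices $X_i$, the process $\Tr\exp\sum_i(X_i-\log\EE_{i-1}e^{X_i})$ is a supermartingale~\cite{Tropp}. Applying this to the coins tossed at level $w$ gives $\EE\Tr\exp(\frac p2V_w-V_{w+1})\le d$. So with probability at least $1-N^{-2}$, for all $w<W$,
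\begin{equation}\label{eq:span}
V_w\preceq(2/p)(V_{w+1}+4LI).
\end{equation}

Assume both events. Set $\omega(j)=w$ for $j\in S_w\setminus S_{w+1}$, and write
$$b_j=\Pi_{S_{w+1}}a_j=u_j+\sqrt\lambda e_j .$$
Then $|u_j|\le1$, and vectors $b_j$ of different levels are orthogonal. By \eqref{eq:ridge} and \eqref{eq:span}, $\sum_{\omega(j)=w}u_ju_j^T\preceq(8L\lambda/p)I$.

\emph{Batches.} Fix a level $w$ and use the inner product with norm $|y|_w^2=|y|^2+H^{(w)}(y)$. The vectors $e_j$ of level $w$ lie in the kernel of $H^{(w)}$. They are thus still orthonormal and orthogonal to the $u_j$ of that level. Since the process has ended, $|u_j|_w^2\le2$.

Let $P_0=S_w\setminus S_{w+1}$. Given $P_t$, let $A_t=\sum_{j\in P_t}u_j\otimes u_j$ in this inner product. Apply Theorem~\ref{thm:KS} to the rank one operators of the vectors $(A_t+\lambda I)^{-1/2}u_j$, and let $P_{t+1}$ be one of the two sign classes. As $13\sqrt{2/\lambda}<1/4$,
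$$-\tfrac18(A_t+\lambda I)\preceq A_{t+1}-\tfrac12A_t\preceq\tfrac18(A_t+\lambda I).$$
It follows that $A_t\preceq3(A_{t+1}+\lambda I)$ and $A_t\preceq(5/8)^tA_0+\frac\lambda3I$. Choose $t_0=O(\ell)$ with $(5/8)^{t_0}\le p/(16L)$. Since $|\cdot|\le|\cdot|_w$, the last inequality gives $\sum_{j\in P_{t_0}}u_ju_j^T\preceq\lambda I$ in the Euclidean sense.

The batches of level $w$ are $P_0\setminus P_1,\ldots,P_{t_0-1}\setminus P_{t_0},P_{t_0}$, in this order. For $j\in P_t\setminus P_{t+1}$, let $\tilde a_j$ be the projection of $b_j$ orthogonal to $\{b_i:i\in P_{t+1}\}$ in the inner product of level $w$. For $j\in P_{t_0}$ let $\tilde a_j=b_j$. In both cases $\tilde a_j$ is $a_j$ plus a combination of the $a_i$ from later batches. So we can define $o_{ij}$ by
$$\tilde a_j=\tilde v_j+\sum_io_{ij}e_i+\sqrt\lambda e_j .$$
Two batches belong to the same class if they have the same position within their levels and their levels have the same parity.

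\emph{The estimates.} By \eqref{eq:ridge}, the Gram matrix of the $\tilde a_j$ in a batch $P_t\setminus P_{t+1}$ has norm at most $4\lambda$ in the inner product of its level. The same then holds in the Euclidean inner product, and there it also holds for $P_{t_0}$. Different levels span orthogonal subspaces, so
\begin{equation}\label{eq:aframe}
\sum_{l\in\cJ}\tilde a_l\tilde a_l^T\preceq4\lambda I .
\end{equation}
This gives the first bound in \eqref{eq:frame}. For $j$ of level $w$ we have $|\tilde a_j|_w^2\le|b_j|_w^2\le\lambda+2$, that is,
\begin{equation}\label{eq:column}
\Big|\tilde v_j+\sum_io_{ij}e_i\Big|_w^2\le2 .
\end{equation}
This gives the second bound.

For the third, fix $i$. If $\omega(l)<\omega(i)$, then $\tilde a_l\perp a_i$, so $\sqrt\lambda\,o_{il}=-\langle\tilde v_l,v_i\rangle$. These $l$ contribute at most $4$. If $l$ lies in an earlier batch of the level $w$ of $i$, then $\langle\tilde a_l,b_i\rangle_w=0$, so $\sqrt\lambda\,o_{il}=-\langle\tilde a_l,u_i\rangle_w$. The class has at most one such batch, and it contributes at most $8$.

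Finally, let $j\in\cJ$ have level $w$, and let $J\subset\cJ$ be a batch of level $w+k>w$. Then $k\ge2$. The vectors $\tilde v_l$ with $l\in J$ are combinations of the $v_i$ with $i\in S_{w+k}$. By \eqref{eq:aframe}, the matrix of coefficients has norm at most $2$. Hence $\sum_{l\in J}\tilde v_l\tilde v_l^T\preceq4V_{w+k}$, and
$$\sum_{l\in J}\Big(c(\tilde v_j,\tilde v_l)+\sum_io_{ij}^2o_{il}^2\Big)\le12\sum_{i\in S_{w+k}}\big(c(\tilde v_j,v_i)+o_{ij}^2\big).$$
Multiply by $\Lambda^k$, sum over $k$, and use \eqref{eq:column} to obtain \eqref{eq:decay}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:frame}}\label{sec:proof}

Apply Lemma~\ref{lem:order} with $\lambda=C_0\ell^5$, where $C_0$ is a large constant. None of the constants below depends on $C_0$. Renumber the indices so that the batches are consecutive intervals. We round the batches in order. When we reach the batch containing $i$, we start from
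$$x_i^0=\lambda^{-1/2}\sum_jo_{ij}\Delta_j,$$
and after rounding we set $\Delta_i=x_i-x_i^0$. The definition of $\tilde v_j$ gives
\begin{equation}\label{eq:sum}
\sum_jx_jv_j=\sum_j\Delta_j\tilde v_j .
\end{equation}
Put $\cK=K\times[-1,1]^n$ and $p_j=\big(\tilde v_j/(2\sqrt\lambda),\,(o_{ij})_{i\le n}\big)$. We will maintain, for every class $\cJ$, that
\begin{equation}\label{eq:goal}
\Big\|\sum_{j\in\cJ\text{ rounded}}\Delta_jp_j\Big\|_\cK\le C\ell^{3/2}.
\end{equation}
This is enough. There are $O(\ell)$ classes, so the last $n$ coordinates of \eqref{eq:goal} give $|x_i^0|\le C\ell^{5/2}\lambda^{-1/2}\le1$. The next batch therefore starts inside the cube. At the end, the first $d$ coordinates and \eqref{eq:sum} give discrepancy $O(\sqrt\lambda\,\ell^{5/2})=O(\ell^5)$.

\paragraph{The map of a class.}
Fix $\cJ$. The matrix $B$ with columns $\tilde v_j/(2\sqrt\lambda)$, $j\in\cJ$, is a contraction by \eqref{eq:frame}. Let $o_i=(o_{ij})_{j\in\cJ}$, and for $z\in\RR^\cJ$ define
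$$\Psi(z)=\Big(\EE F\big(Bz+(I-BB^T)^{1/2}G\big),\ \big(e^{|o_i|^2/2}\sin\langle o_i,z\rangle\big)_{i\le n}\Big)\in C\cK .$$
Then $\EE\partial_j\Psi(G)=p_j$. By \eqref{eq:frame} and Jensen's inequality,
$$\EE|\partial_j\Psi(G)|^2\le C,\qquad\EE|\partial_j\partial_l\Psi(G)|^2\le C\Big(c(\tilde v_j,\tilde v_l)+\sum_io_{ij}^2o_{il}^2\Big).$$
For $k\in\cJ$ define a Hilbert seminorm on multilinear maps by
$$\|g\|_{(k)}^2=\sum_{\alpha\ni k}20^{|\alpha|}W_k(\alpha)|\hat g(\alpha)|^2,\qquad
W_k(\alpha)=2^{\#\{l\in\alpha:\ l>k\}}\Lambda^{\omega(\max\alpha)-\omega(k)} .$$
Let $\delta=L^{-14}$, and apply Lemma~\ref{lem:pisier} to $\Psi$ with $\eps$ a small constant multiple of $\delta$. We have
$$W_k(\alpha)\le2^{|\alpha|}\Big(1+\sum_{l\in\alpha:\ \omega(l)>\omega(k)}\Lambda^{\omega(l)-\omega(k)}\Big).$$
So by \eqref{eq:decay} the remainder $r$ satisfies $\|r\|_{(k)}\le\delta$ for all $k$. Moreover,
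\begin{equation}\label{eq:inK}
\sum_{j\in\cJ}\sigma_jp_j+r(\sigma)\in C\ell\,\cK\qquad\text{for all }\sigma\in\{-1,1\}^\cJ .
\end{equation}

\paragraph{Rounding a batch.}
Each rounded batch of $\cJ$ comes with two measures $\nu_1,\nu_2$ from Lemma~\ref{lem:main}. For $i=1,2$, let $r_i$ be the function of the remaining variables obtained by averaging $r$ over the product of the measures $\nu_i$ of the rounded batches. We claim that after $t$ batches of $\cJ$, for every remaining $k$,
\begin{equation}\label{eq:induction}
\|r_i\|_{(k)}\le\delta(1+t/L),\qquad\|r_i(0)\|_\cK\le t/L .
\end{equation}
A class has at most $L$ batches. So averaging \eqref{eq:inK}, with the remaining variables uniform, gives $\|\sum_j(\EE_{\nu_i}\sigma_j)p_j\|_\cK\le C\ell+1$, where $j$ runs over the rounded indices. By part (i) of Lemma~\ref{lem:main}, this implies \eqref{eq:goal}.

To prove \eqref{eq:induction}, let $J$ be the next batch of $\cJ$. For $\sigma\in\{-1,1\}^J$, regard $r_i(\sigma,\cdot)$ as a function of the later variables of the class. Let $k$ range over these later variables, and put
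$$\phi_i(\sigma)=\Big(r_i(\sigma,0),\ \big(\sqrt\Lambda\,r_i(\sigma,\cdot)\big)_k\Big),\qquad
f_i(\sigma)=\Big(r_i(\sigma,0),\ \big(\sqrt\Lambda\,\|r_i(\sigma,\cdot)\|_{(k)}\big)_k\Big).$$
The $k$-th entry of $\phi_i$ is measured in $\|\cdot\|_{(k)}$. The triangle inequality gives $|D_jf_i|\le|D_j\phi_i|$. If $j\in\alpha\cap J$, then every $k\in\alpha\setminus J$ has a higher level than $j$, and so
$$1+\Lambda\sum_{k\in\alpha\setminus J}W_k(\alpha)\le1+\big(2^{|\alpha\setminus J|}-1\big)\Lambda^{\omega(\max\alpha)-\omega(j)}\le W_j(\alpha).$$
Consequently
$$\sum_{\alpha\subset J:\ \alpha\ni j}20^{|\alpha|}|\hat\phi_i(\alpha)|^2\le\|r_i\|_{(j)}^2\le4\delta^2 .$$

The required functions are evaluable. First, $r_i$ is a single average of $r$ over an explicit product measure, so its cost does not compound from batch to batch. Next, split the inner product of $\|\cdot\|_{(k)}$ according to $\omega(\max\alpha)$. Without the power of $\Lambda$, the terms with $\omega(\max\alpha)\le w$ form, by Parseval's identity, an average over random signs. In this average the variables of level above $w$ are set to zero, and the others are scaled by $\sqrt{20}$ or $\sqrt{40}$. These points lie in $[-7,7]^\cJ$, and the powers of $\Lambda$ are at most $N^2$.

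We round $J$ by applying Lemma~\ref{lem:main} to $\phi=(\phi_1,\phi_2)/3\delta$ and $f=(f_1,f_2)/3\delta$. The body $\cK$ contains the unit ball and $\EE\|G\|_\cK\le CL$ by \eqref{eq:gauss}. Gaussian concentration thus gives $\EE\exp\|G\|_\cK\le N^C$. So if a vector is dominated by $L^{11}G$, then with probability $1-N^{-3}$ all its coordinates are at most $L^{12}/2$, and a given block of length $d+n$ has $\cK$-norm at most $CL^{12}$.

By part (ii) of the lemma, $r_i(0)$ therefore changes by at most $C\delta L^{12}\le1/L$ in $\cK$-norm. By convexity, and then by part (ii) again,
$$\big\|\EE_{\nu_i}r_i(\sigma,\cdot)\big\|_{(k)}\le\EE_{\nu_i}\|r_i(\sigma,\cdot)\|_{(k)}
\le\EE\|r_i(\sigma,\cdot)\|_{(k)}+\frac{3\delta L^{12}}{\sqrt\Lambda}\le\|r_i\|_{(k)}+\frac\delta L,$$
where the last expectation is over uniform $\sigma$. This proves \eqref{eq:induction}. There are $O(L\ell)$ batches in all, so the total probability of failure is at most $1/n$. Theorem~\ref{thm:main} follows.

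For Theorem~\ref{thm:frame}, take one class consisting of one batch, with $o_{ij}=0$ and $\lambda=1/4$, and start from the given point $x^0$. Then \eqref{eq:frame} and \eqref{eq:decay} hold, and \eqref{eq:goal} is the required bound. \hfill$\Box$

\end{document}
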